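# Quantum Brownian motion at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a lattice quantum particle coupled, translation invariantly, to a massless Bose field at positive temperature. The form factor is analytic, and the particle is slower than the field quanta. We prove that the particle diffuses for every nonzero coupling and every temperature. The diffusion matrix is finite and positive definite, a local central limit theorem holds, and the velocity autocorrelation decays exponentially. The mass is independent of the coupling, no internal degree of freedom is needed, and the three-dimensional case is included. The method also proves return to equilibrium for the Ohmic spin-boson model at arbitrary coupling and tunnelling.

## 1. Introduction

### 1.1 The model

The particle has Hilbert space $\ell^2(\mathbb Z^d)\otimes\mathbb C^N$, position $X$, and Hamiltonian
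$$H=\varepsilon(k)+S,\qquad \varepsilon(k)=\sum_z h(z)e^{-ik\cdot z}.$$
Its velocity is $V=\nabla\varepsilon(k)$. The lattice is embedded in $\mathbb R^\nu$, where $1\le d\le\nu$. The total Hamiltonian is formally
$$H+\int_{\mathbb R^\nu}|q|\,a_q^*a_q\,dq+\lambda W\int_{\mathbb R^\nu}\varphi(|q|)\big(e^{-iq\cdot X}a_q^*+e^{iq\cdot X}a_q\big)\,dq .$$
Here $S$ and $W$ are Hermitian matrices and $\varphi$ is real. We assume either that $\nu\ge2$, or that $d=\nu=N=1$ with nearest-neighbour hopping. We also assume:

**(H1)** The function $h$ is real, even and exponentially decaying, and its support generates $\mathbb Z^d$. The particle is *subsonic*: $v:=\max|\nabla\varepsilon|<1$.

**(H2)** $W\neq0$, and $S,W$ have no nontrivial common invariant subspace. The spinless case $N=1$, $W=1$ is allowed.

**(H3)** The spectral density has the form $|S^{\nu-1}|\,\omega^{\nu-1}\varphi(\omega)^2=\omega F(\omega)^2$. The function $F$ is even or odd, real on $\mathbb R$, and has finitely many real zeros. It is analytic in a strip around $\mathbb R$, where it is $O(e^{-a|\omega|})$ for every $a$.

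An example is the spinless polaron with $d=\nu=3$, $\varphi(\omega)=\omega^{\pm1/2}e^{-\omega^2}$, and $\varepsilon(k)=m^{-1}\sum_i(1-\cos k_i)$ with $m>\sqrt3$.

Initially the particle has density matrix $\rho$, and the field is thermal at inverse temperature $\beta$. Let $\langle A\rangle_{\rho,t}$ be the expectation of $A$ at time $t$, and let $\mu_t(x)$ be the probability of finding the particle at $x$. Let $\langle\cdot\rangle_\beta$ be the equilibrium state of the coupled system on translation-invariant observables. Precise definitions are in Section 2.

### 1.2 Results

**Theorem 1.** *Assume (H1)–(H3). For every $\lambda\neq0$ and every $\beta\in(0,\infty)$ there is a real positive definite matrix $D$ such that the following hold as $t\to\infty$, for every finitely supported $\rho$.*

*(a) Diffusion:* $\ \sum_x x_ix_j\,\mu_t(x)=2D_{ij}t+O(1)$.

*(b) Local central limit theorem:*
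$$\sup_x\left|\mu_t(x)-\frac{e^{-x\cdot D^{-1}x/4t}}{(4\pi t)^{d/2}\sqrt{\det D}}\right|=O(t^{-(d+1)/2}).$$
*For an arbitrary density matrix $\rho$, the same difference tends to zero in $\ell^1(\mathbb Z^d)$.*

*(c) Thermalization: $\langle A\rangle_{\rho,t}\to\langle A\rangle_\beta$ for every bounded translation-invariant observable $A$. The convergence is exponential if $A$ is a particle observable of finite range.*

*(d) Green–Kubo formula: $\mathcal C_{ij}(t)=\langle V_i(t)V_j\rangle_\beta$ decays exponentially, and $p\cdot Dp=\operatorname{Re}\int_0^\infty p\cdot\mathcal C(t)p\,dt$ for $p\in\mathbb R^d$.*

Replacing the lattice by a single site gives the spin-boson model.

**Theorem 2.** *Consider the single-site model. Assume (H2) and (H3), and that $F$ has no real zeros. For every $\lambda\ne0$ and $\beta\in(0,\infty)$, the Liouvillean has a simple eigenvalue $0$ and otherwise purely absolutely continuous spectrum. Every normal state converges weakly to equilibrium. For product initial states as above, the reduced density matrix converges exponentially fast.*

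### 1.3 Previous results and what is new

De Roeck and Spehner [DS] derive a Lindblad equation for a model of this type in the limit $\lambda\to0$, with mass and time of order $\lambda^{-2}$. Erdős [E] derives a Boltzmann equation at fixed mass, also for times of order $\lambda^{-2}$.

To my knowledge, the best results for $t\to\infty$ at fixed coupling are the following.

- De Roeck, Fröhlich and Pizzo [DFP] prove diffusion for small $\lambda$ when the field is replaced by independent reservoirs at the lattice sites.
- De Roeck and Fröhlich [DF] prove diffusion for the Hamiltonian above, with an analytic form factor. They need field dimension at least 4, small $\lambda$, mass of order $\lambda^{-2}$, and an internal degree of freedom.
- De Roeck and Kupiainen [DK] reach $d=3$ for optical phonons. They also need small $\lambda$, mass of order $\lambda^{-2}$, and an internal degree of freedom.

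The introduction of [DK] poses two open problems. One is linear dispersion in $d=3$. The other, called "much more difficult and interesting", is to relax the large mass assumption. Theorem 1 solves both for subsonic particles under (H3). It also removes the weak coupling assumption and the internal degree of freedom.

For the spin-boson model, return to equilibrium was known at weak coupling [JP, BFS, DJ], and ergodicity at arbitrary coupling with small tunnelling [KMS]. The fully coupled problem is posed in [M].

The proof uses compactness and gives no explicit bounds on $D$ or on the rates. It does not cover supersonic particles, optical phonons or nonanalytic form factors, so it does not contain the results of [DK].

### 1.4 Method

We make no expansion around a Markov approximation. In the spirit of Lax and Phillips [LP] and of the complex translations in [JP], we conjugate the Liouvillean by a weight that discounts outgoing radiation. Our weight is a ratio of two *additive* functionals of the bosons. It makes the generator dissipative up to an arbitrarily small error, whatever $\lambda$ is.

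The only obstructions to a spectral gap are then approximate eigenvectors with no incoming or outgoing radiation. Like bound states in scattering theory [DG], they are killed by incoming and outgoing annihilation operators, and hence by the commutator of the two.

At high frequency this commutator is an explicit hopping operator, for every $\lambda\neq0$. This excludes all obstructions except equilibrium. Physically, the commutator describes two-boson scattering, the known source of friction for slow impurities [CF].

## 2. The Liouvillean

Constants may depend on all parameters of the model. The number $\kappa>0$ is fixed and sufficiently small. Scalar products are linear in the second argument.

### 2.1 Representation

We use the Araki–Woods representation [AW] in the glued form of [JP]. Let $\mathfrak h=L^2(\mathbb R\times S^{\nu-1},ds\,d\theta)$, with $d\theta$ normalized. Put $\omega=-i\partial_s$ and $f_t(s,\theta)=f(s-t,\theta)$.

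Let $\mathcal F$ be the Fock space over $\mathfrak h$, with vacuum $\mathrm{vac}$ and number operator $\mathcal N$. Put $L_f=d\Gamma(\omega)$ and $\Phi(f)=a(f)+a^*(f)$. Using the unitary Fourier transform in $s$, define
$$\hat g(\omega)=F(\omega)\Big(\frac{\omega}{1-e^{-\beta\omega}}\Big)^{1/2},\qquad g_x(s,\theta)=g(s-\theta\cdot x),\qquad \tilde g_x=e^{-\beta\omega/2}g_x .$$
By (H3), the functions $e^{\sigma\omega}g$ decay exponentially in $s$, uniformly for bounded real $\sigma$.

Let $\mathcal H$ be the space of square-summable kernels $\xi(x,\tilde x)\in M_N(\mathbb C)\otimes\mathcal F$, with the Hilbert–Schmidt norm on matrices. Fixing $x$ gives a *row* and fixing $\tilde x$ gives a *column*. A particle operator $O$ acts by left multiplication, and $\tilde O$ denotes right multiplication. With $P_x=|x\rangle\langle x|\otimes W$, set
$$Q=H+\lambda\sum_xP_x\Phi(g_x),\qquad \tilde Q=\tilde H+\lambda\sum_x\tilde P_x\Phi(\tilde g_x),\qquad L=L_f+Q-\tilde Q .$$

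The observable algebra $\mathcal M$ is the von Neumann algebra generated by the left particle operators and by the $e^{i\Phi(f)}$ with
$$\hat f(-\omega,\theta)=\pm e^{-\beta\omega/2}\,\overline{\hat f(\omega,\theta)} .$$
The sign is the parity of $F$. The algebra $\tilde{\mathcal M}$ is defined in the same way, with right particle operators and $e^{+\beta\omega/2}$.

We use the following standard facts [AW, JP, DJP].

- $\mathcal M$ and $\tilde{\mathcal M}$ commute. The vacuum is cyclic and separating for the field part of $\mathcal M$.
- $L$ is essentially self-adjoint on $D(L_f)\cap D(\mathcal N)$. The group $U(t)=e^{-itL}$ preserves each $D(\mathcal N^k)$. On vectors with finitely many bosons it is given by its convergent Dyson series.
- The evolution $A(t)=U(-t)AU(t)$ preserves $\mathcal M$ and $\tilde{\mathcal M}$.

Let $\Omega_0(x,\tilde x)=\delta_{x\tilde x}\,1\otimes\mathrm{vac}$. Elements of $\mathcal M$ act column by column, so they act on $\Omega_0$. For finitely supported $\rho$,
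$$\langle A\rangle_{\rho,t}:=\langle\rho^{1/2}\otimes\mathrm{vac},A(t)\,\rho^{1/2}\otimes\mathrm{vac}\rangle=\langle\rho\otimes\mathrm{vac},A(t)\Omega_0\rangle .$$
The first expression defines $\langle A\rangle_{\rho,t}$ for every $\rho$.

### 2.2 Fibres and the equilibrium vector

The translation $T_l$ shifts $x$ and $\tilde x$ by $l\in\mathbb Z^d$, and each boson coordinate $s$ by $\theta\cdot l$. It commutes with $L$.

For $p\in\mathbb T^d$, let $\mathcal H_p$ be the space of kernels with $T_l\Psi=e^{-ip\cdot l}\Psi$ whose rows lie in $\mathcal H$. The norm $\|\Psi\|_p$ is the norm of one row, or equivalently of one column. The group $U(t)$ acts unitarily on $\mathcal H_p$, and we again call its generator $L$. Put
$$\mathcal M_p=\{A\in\mathcal M:\ T_lAT_l^*=e^{-ip\cdot l}A\ \text{ for all } l\},\qquad \mathcal E=e^{\kappa(|X|+|\tilde X|)}+d\Gamma(e^{\kappa|s|}).$$

**Lemma 1.** *There is $\Omega\in\mathcal H_0$ with the following properties.*

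*(a) $L\Omega=0$, and the row $x=0$ of $\Omega$ lies in $D(\mathcal E^2)$.*

*(b) For finitely supported $\rho$ there is $\Upsilon\in D(\mathcal E^2)$ with $\langle\rho\otimes\mathrm{vac},A\Omega_0\rangle=\langle\Upsilon,A\Omega\rangle$ for all $A\in\mathcal M$.*

*(c) If $A\in\mathcal M$ and $A\Omega=0$, then $A=0$. Moreover, $\mathcal M_p\Omega$ is dense in $\mathcal H_p$.*

*Proof.* This is Araki's construction of the perturbed KMS vector (see [DJP]). Let $\tilde Q(\sigma)=e^{\sigma L_f}\tilde Qe^{-\sigma L_f}$, defined by its action on the form factors. Put
$$\Gamma=\sum_{m\ge0}(-1)^m\int_{0<\sigma_1<\dots<\sigma_m<\beta/2}\tilde Q(\sigma_1)\cdots\tilde Q(\sigma_m)\,d\sigma .$$
The inverse $\Gamma^{-1}$ is the same series with reversed order and no signs.

A hop by $z$ multiplies $\mathcal E$ by at most $e^{\kappa|z|}$. Adding a boson multiplies it by at most $1+e^{\kappa|s-\theta\cdot\tilde x|}$. Hence
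$$\|\mathcal E^2\tilde Q(\sigma)\xi\|\le C\|\mathcal E^2(\mathcal N+1)^{1/2}\xi\|\qquad(|\sigma|\le\beta/2).$$
On finite-boson vectors in $D(\mathcal E^2)$, the $m$-th terms of $\Gamma^{\pm1}$, and of their adjoints, are therefore $O(C^m/\sqrt{m!})$ in the $\mathcal E^2$-norm. Products of these series also converge absolutely. Define $\Omega=\Gamma\Omega_0$, row by row.

Termwise, $[L_f,\Gamma]=\tilde Q\Gamma-\Gamma\tilde Q(\beta/2)$. Also $\tilde Q(\beta/2)\Omega_0=Q\Omega_0$, and $Q$ commutes with $\Gamma$. So $L_f\Omega=\tilde Q\Omega-Q\Omega$, which proves (a).

Each $\tilde Q(\sigma)$ is a linear combination of self-adjoint operators affiliated with $\tilde{\mathcal M}$. Thus
$$\langle\xi,A\Omega_0\rangle=\langle(\Gamma^{-1})^*\xi,A\Omega\rangle$$
for $A\in\mathcal M$ and finite-boson $\xi\in D(\mathcal E^2)$. This gives (b). It also shows that $A\Omega=0$ implies $A\Omega_0=0$, and hence $A=0$.

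Finally, put $Q(\sigma)=e^{-\sigma L_f}Qe^{\sigma L_f}$. Then $\tilde Q(\sigma)\Omega_0=Q(\beta/2-\sigma)\Omega_0$, so $\Omega$ is also given by the series for $\Gamma$ with $Q(\sigma)$ in place of $\tilde Q(\sigma)$. The $Q(\sigma)$ are linear combinations of self-adjoint operators affiliated with $\mathcal M_0$. Inverting this series therefore gives $\Omega_0\in\overline{\mathcal M_0\Omega}$.

The space $\mathcal M_0\Omega_0$ is dense, because the vacuum is cyclic and $\mathcal M_0$ contains $\sum_lT_l(|z\rangle\langle0|\otimes A)T_l^*$ for every spin-field observable $A$. Multiplication by $e^{ip\cdot X}$ gives the claim for all $p$. ∎

The equilibrium state is $\langle A\rangle_\beta=\langle\Omega,A\Omega\rangle_0/\|\Omega\|_0^2$, for $A\in\mathcal M_0$.

### 2.3 Propagation bounds

Let $Y$ be one of $|X|$, $|\tilde X|$, $\max(|X|,|\tilde X|)$. Put $|\xi|_k=\|(1+Y)^k\xi\|$, and let $\mathcal S_Y$ be the space on which all these norms are finite.

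For $\Psi\in\mathcal H_p$, the pairing of kernels satisfies $|\langle\xi,\Psi\rangle|\le C|\xi|_d\|\Psi\|_p$ and is preserved by $U(t)$. We write $\langle\xi,O\Psi\rangle$ for $\langle O^*\xi,\Psi\rangle$.

A family $O_x$ of particle operators is *local* if $\|\langle y|O_x|z\rangle\|\le Ce^{-c(|y-x|+|z-x|)}$. Fix $v<v_1<v_2<1$ and put $I_T=1(Y\le v_2T)$.

**Lemma 2.** *(a) For some $k$ and all $T\geq1$, $\ |(1-I_T)U(\pm T)\xi|_d\le CT^{-1}|\xi|_k$.*

*(b) Let $O_x$ be local and act on a side whose position is controlled by $Y$. For every $k$ there are $k',C$ such that, for all $t,x,\theta$,*
$$|O_x(t)\xi|_k\le C\,\frac{(1+|t-\theta\cdot x|)^{k'}}{(1+|t|+|x|)^{k}}\,|\xi|_{k'} .$$

*Proof.* Conjugating $L$ by $e^{\mu e\cdot X}$, with $|e|=1$, adds a bounded operator of norm at most $\mu v+O(\mu^2)$. For small $\mu>0$ this gives the Combes–Thomas bound
$$\|1(X=x)U(t)1(X=z)\|\le e^{-\mu(|x-z|-v_1|t|)},\tag{1}$$
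and likewise for $\tilde X$. Commuting $L$ with $(1+Y)^k$ gives $|U(t)\xi|_k\le C(1+|t|)^k|\xi|_k$. Since $|\xi|_k^2\le\|\xi\|\,|\xi|_{2k}$, it suffices to prove decay of arbitrary order with the plain norm on the left.

For (a), split $\xi$ at $Y=(v_2-v_1)T/2$. Use (1) on the inner part and the moments of $\xi$ on the outer part.

For (b), let $r=|t|+|x|$ and $c=(1-v_1)/2$. Then $|x|-v_1|t|\ge cr-|t-\theta\cdot x|$. If $|t-\theta\cdot x|\ge cr/3$, the claim is trivial. Otherwise split $\xi$ at $Y=cr/3$ and argue as in (a). ∎

In particular, for every Schwartz function $u$, uniformly in $\theta$,
$$\sum_x\int|u(t-\theta\cdot x)|\;|O_x(t)\xi|_k\,dt\le C|\xi|_{k'} .\tag{2}$$

We use (H2) in the following form. Let $\Pi_0$ project onto $\operatorname{Ran}W$, and let $\Pi_{j+1}$ project onto $\operatorname{Ran}\Pi_j+S\operatorname{Ran}\Pi_j$. Each $\Pi_j$ commutes with $W$. Therefore
$$\frac d{dt}\Pi_j(t)=i[S,\Pi_j](t),\qquad\text{and}\qquad \Pi_j=1\ \text{ for large }j.\tag{3}$$

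## 3. A dissipative weight

For a boson $b=(s,\theta)$ and particle positions $x,\tilde x$, define
$$w_\pm(b)=\Big(e^{\mp\kappa(s-\theta\cdot x)}+e^{\mp\kappa(s-\theta\cdot\tilde x)}\Big)^{-1}.$$
Bosons move towards $s=+\infty$. So $w_+$ is large when a boson has passed both positions, and $w_-$ is large when it has reached neither. For $y=x$ and for $y=\tilde x$,
$$w_\pm\le e^{\kappa|s-\theta\cdot y|},\qquad w_++w_-\ge\tfrac12e^{-\kappa|s-\theta\cdot y|}.\tag{4}$$

Let $Z_\pm=d\Gamma(w_\pm)$ and $Z=Z_++Z_-$. These operators are translation invariant. A hop by $z$ changes them by a factor of at most $e^{\kappa|z|}$, and $Z\le2\mathcal E^2$. For $0\le\delta_\pm\le\delta\le1$, set
$$A_\pm=1+\delta_\pm Z_\pm,\qquad \Xi=\Big(\frac{A_-}{A_+}\Big)^{1/2},\qquad \Theta=\sum_\pm\frac{\delta_\pm Z_\pm}{A_\pm}\le2 .$$

**Lemma 3.** *There is a bounded operator $B$ on $\mathcal H_p$ such that $\mathcal A=-iL+B$ satisfies $e^{t\mathcal A}\Xi\psi=\Xi U(t)\psi$ for all $\psi\in D(\Xi)$. Moreover, with $c,C>0$ independent of $\delta$ and $\delta_\pm$,*
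$$\operatorname{Re}\langle\xi,B\xi\rangle\le-c\|\Theta^{1/2}\xi\|^2+C\delta\|\xi\|^2,\qquad \|B\xi\|\le C\|\Theta^{1/2}\xi\|+C\sqrt\delta\,\|\xi\| .\tag{5}$$

*Proof.* We compute $B=-i(\Xi L\Xi^{-1}-L)$ term by term. Put $G=\log\Xi$.

*Free field.* Since $\partial_sw_\pm=\pm\kappa w_\pm$, this contribution is $\sum_b\partial_{s_b}G=-\kappa\Theta/2$.

*Hopping.* Regard $x$ as a real variable, and put
$$\pi_\pm=\frac{e^{\pm\kappa\theta\cdot x}}{e^{\pm\kappa\theta\cdot x}+e^{\pm\kappa\theta\cdot\tilde x}},\qquad \Theta_1=\sum_{\pm,b}\frac{\delta_\pm\pi_\pm(b)w_\pm(b)}{A_\pm},\qquad\Theta_2=\Theta-\Theta_1 .$$
The gradient $\nabla_xG$ is $\kappa/2$ times the sum defining $\Theta_1$, with a factor $\theta_b$ inserted in each term. Each term of that sum has logarithmic gradient at most $3\kappa$. Consequently
$$|\nabla_xG|\le\tfrac\kappa2\Theta_1,\qquad|\nabla^2_xG|\le C\kappa^2\Theta_1,\qquad|\nabla_x\Theta_1|\le3\kappa\Theta_1 .$$
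The left hopping contributes
$$-i\sum_zh(z)\big(e^{G(x)-G(x-z)}-1\big)\xi(x-z)=\nabla_xG\cdot(V\xi)(x)+\text{remainder}.$$
By Taylor's formula, the kernel of the remainder is at most
$$C\kappa^2|z|^2e^{C\kappa|z|}|h(z)|\,\Theta_1(x)^{1/2}\Theta_1(x-z)^{1/2}.$$
Similarly, commuting $\Theta_1^{1/2}$ with $V$ gives $\|\Theta_1^{1/2}V\xi\|\le(v+C\kappa)\|\Theta_1^{1/2}\xi\|$. The matrix element of this contribution between $\eta$ and $\xi$ is therefore at most
$$\tfrac\kappa2(v+C\kappa)\,\|\Theta_1^{1/2}\eta\|\,\|\Theta_1^{1/2}\xi\|,$$
where $C$ is independent of small $\kappa$. The right hopping obeys the same bound with $\Theta_2$. We fix $\kappa$ so that $v+C\kappa<1$. The free field term then dominates the sum of the two hopping terms.

*Interaction.* Write Fock vectors as functions of a finite boson configuration $\mathsf c$. With the usual measure on configurations,
$$\langle\eta,a^*(f)\xi\rangle=\iint\overline{\eta(\mathsf c\cup b)}f(b)\xi(\mathsf c)\,db\,d\mathsf c,\qquad \iint\phi(\mathsf c\cup b,b)\,db\,d\mathsf c=\int\sum_{b\in\mathsf c}\phi(\mathsf c,b)\,d\mathsf c .$$
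Conjugation by $\Xi$ inserts the factor $\Xi(\mathsf c\cup b)/\Xi(\mathsf c)$ in $a^*$, and its inverse in $a$. Both factors differ from $1$ by at most $y_++y_-$, where $y_\pm=\delta_\pm w_\pm(b)/A_\pm(\mathsf c)$. By (4),
$$y_\pm^2=\frac{\delta_\pm w_\pm(b)}{A_\pm(\mathsf c\cup b)}\,y_\pm(1+y_\pm)\le\frac{\delta_\pm w_\pm(b)}{A_\pm(\mathsf c\cup b)}\;2\delta e^{2\kappa|s-\theta\cdot x|},$$
and the same holds with $\tilde x$. The fraction, summed over the bosons of a configuration, is at most $\Theta$. By Cauchy–Schwarz and the decay of the form factors, the interaction contributes at most
$$C\sqrt\delta\,\big(\|\Theta^{1/2}\eta\|\,\|\xi\|+\|\eta\|\,\|\Theta^{1/2}\xi\|\big).$$

Adding the three contributions and using Young's inequality gives (5).

For finite-boson $\psi\in D(\Xi)$, the operator $\Xi$ maps the Dyson series of $U(t)\psi$ term by term to that of $e^{t\mathcal A}\Xi\psi$, expanded around $\Xi e^{-itL_f}\Xi^{-1}$. Both series converge. Since $\Xi$ is closed and such $\psi$ form a core, the intertwining relation follows. ∎

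**Definition.** A bounded sequence $\Psi_n\in\mathcal H_p$ is *quiet* if there are real numbers $E_n$ and a constant $C$ with
$$\|(L-E_n)\Psi_n\|_p\to0,\qquad \limsup_n\|1(Z>\Lambda)\Psi_n\|_p^2\le C/\Lambda\quad\text{for all }\Lambda>0.$$
For a quiet sequence, $U(t)\Psi_n=e^{-itE_n}\Psi_n+o(1)$ for each $t$.

**Lemma 4.** *Every eigenvector $\Psi$ of $L$ in $\mathcal H_p$ lies in $D(Z^{1/2})$. In particular, the constant sequence $\Psi$ is quiet.*

*Proof.* Take $\delta_+=\delta$ and $\delta_-=0$. Then $\xi=\Xi\Psi$ is an eigenvector of $\mathcal A$ with imaginary eigenvalue, so $\operatorname{Re}\langle\xi,B\xi\rangle=0$. By (5),
$$\langle\Psi,Z_+(1+\delta Z_+)^{-2}\Psi\rangle\le C\|\Psi\|^2 .$$
Let $\delta\to0$. For $Z_-$, take $\delta_+=0$ and $\delta_-=\delta$, and use that $\Xi^{-1}\Psi$ is an eigenvector of $\mathcal A^*$ with imaginary eigenvalue. ∎

We also need a short-time estimate. By (4), $\|(Q-\tilde Q)e^{-itL_f}\xi\|\le C\|(1+Z)^{1/2}\xi\|$ for $|t|\le1$. Duhamel's formula then gives
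$$\|(O(t)-O)\xi\|\le C_O|t|\,\|(1+Z)^{1/2}\xi\|\qquad(|t|\le1)\tag{6}$$
for bounded particle operators $O$ of finite range. This holds on $\mathcal H$, and on $\mathcal H_p$ if $O$ is translation invariant.

## 4. The commutator of incoming and outgoing fields

A *test function* is $f(s,\theta)=f^0(s)\alpha(\theta)$, with $f^0\in C_c^\infty(\mathbb R)$ and $\alpha$ real and continuous. The Heisenberg equation reads
$$U(-t)a(f_t)U(t)=a(f)+\int_0^t(j_f+\tilde j_f)(t')\,dt',\tag{7}$$
where
$$j_f(t)=-i\lambda\sum_x\langle f_t,g_x\rangle P_x(t),\qquad\tilde j_f(t)=i\lambda\sum_x\langle f_t,\tilde g_x\rangle\tilde P_x(t).$$
The coefficients have the form
$$\langle f_t,g_x\rangle=\int\alpha(\theta)u(t-\theta\cdot x)\,d\theta,\qquad u(t)=\int\overline{\hat f^0(\omega)}\,\hat g(\omega)e^{i\omega t}\,d\omega,\tag{8}$$
and similarly for $\tilde g$. For two test functions, put
$$\mathsf C(f_1,f_2)=\iint_{t_1<t_2}[j_{f_1}(t_1),j_{f_2}(t_2)]\,dt_1dt_2 ,$$
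and define $\tilde{\mathsf C}$ in the same way from $\tilde j$. By (2), these operators and their adjoints are continuous on $\mathcal S_Y$ whenever $Y$ controls the corresponding position.

Fix a unit vector $e\in\mathbb R^d$. Call $(f_1,f_2)$ *admissible* if $\alpha_1$ is supported within angle $\pi/8$ of $e$, and $\alpha_2$ within angle $\pi/8$ of $-e$.

**Lemma 5.** *Let $\Psi_n$ be quiet and $(f_1,f_2)$ admissible. Let $\eta_n$ be bounded in $\mathcal H$ and supported in $\{Y\le m,\ Z\le m\}$ for a fixed $m$.*

*(I) If $Y=\max(|X|,|\tilde X|)$, then $\langle\eta_n,(\mathsf C+\tilde{\mathsf C})\Psi_n\rangle\to0$.*

*(II) Let $Y=|X|$. Suppose that $\Psi_n$ is supported where $\tilde x-x$ is within angle $\pi/8$ of $e$ and $|\tilde x-x|\ge r_n$, with $r_n\to\infty$. Then $\langle\eta_n,\mathsf C\Psi_n\rangle\to0$.*

*Proof.* By approximation we may assume that each $\eta_n$ has finitely many bosons. Write $j_i=j_{f_i}+\tilde j_{f_i}$ in case (I), and $j_i=j_{f_i}$ in case (II). For $T\ge1$ put
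$$a_1=a(f_1)+\int_0^{-T}j_1(t)\,dt,\qquad a_2=a(f_2)+\int_0^Tj_2(t)\,dt .$$

*The commutator.* The left side of (7) commutes with $O(t)$ for every particle operator $O$. Hence
$$[a(f_i),O(t)]=-\int_0^t[j_i(t'),O(t)]\,dt'.\tag{9}$$
In case (II) we use this only for left operators $O$, which commute with $\tilde j$ at all times. It follows that
$$[a_1,a_2]=-\iint_{-T<t_1<t_2<T}[j_1(t_1),j_2(t_2)]\,dt_1dt_2.\tag{10}$$
In case (I) the mixed left-right commutators vanish. By (2), it therefore suffices to prove
$$\lim_{T\to\infty}\limsup_n\big|\langle(a_2^*a_1^*-a_1^*a_2^*)\eta_n,\Psi_n\rangle\big|=0 .$$

*Uniform bounds.* By (4), the number of bosons of $\eta_n$ in the supports of $f_1$ and $f_2$ is bounded uniformly in $n$. Expand $a_i^*\eta_n$, $a_2^*a_1^*\eta_n$ and $a_1^*a_2^*\eta_n$, and use the adjoint of (9) to move each $a^*(f_i)$ next to $\eta_n$. By (2), all these vectors are bounded in $\mathcal S_Y$, uniformly in $n$ and $T$.

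It remains to show that, whenever $\zeta_n$ and $a_i^*\zeta_n$ have such uniform bounds,
$$\lim_{T\to\infty}\limsup_n|\langle a_i^*\zeta_n,\Psi_n\rangle|=0.\tag{11}$$

*Proof of (11).* Take $i=2$. By Lemma 2(a) and quietness,
$$|\langle a_2^*\zeta_n,\Psi_n\rangle|\le|\langle U(T)a_2^*\zeta_n,I_T\Psi_n\rangle|+C/T+o(1)\qquad(n\to\infty).$$
In case (I), (7) gives $U(T)a_2^*\zeta_n=a^*(f_{2,T})U(T)\zeta_n$.

In case (II) the same replacement produces the error $\int_0^T\langle\zeta_n,\tilde j_{f_2}(t)U(-T)I_T\Psi_n\rangle\,dt$. On the support of $I_T\Psi_n$ we have $|\theta\cdot\tilde x|\to\infty$, uniformly for $\theta\in\operatorname{supp}\alpha_2$. By (1) and (8), the error tends to zero as $n\to\infty$.

The vector $a^*(f_{2,T})U(T)\zeta_n$ has norm $O(T)$. Every configuration in its support contains a boson with $s\ge T-C$ and $\theta\in\operatorname{supp}\alpha_2$. On the support of $I_T\Psi_n$, both $\theta\cdot x$ and $\theta\cdot\tilde x$ are at most $v_2T$. In case (II) this is because $\theta\cdot(\tilde x-x)\le0$. Thus this boson has $w_+\ge ce^{cT}$, and quietness gives
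$$\limsup_n|\langle a^*(f_{2,T})U(T)\zeta_n,I_T\Psi_n\rangle|\le CT^{1+d/2}e^{-cT/2}.$$
This proves (11) for $i=2$.

For $i=1$ use time $-T$ and the weight $w_-$. In case (II), $\theta\cdot(\tilde x-x)\ge0$ on $\operatorname{supp}\alpha_1$, so the same argument applies. ∎

We now compute $\mathsf C$ at high frequency. Call $\{x,y\}$ a *bond* if $x\ne y$ and $h(x-y)\ne0$. Put
$$K_{xy}=(|x\rangle\langle y|+|y\rangle\langle x|)\otimes W^2 .$$

**Lemma 6.** *Let $\ell_n(O)=\langle O^*\eta_n,\Psi_n\rangle+\langle\xi,O\xi'\rangle$. Here $\eta_n$ is bounded in $\mathcal S_{|X|}$, the kernels $\Psi_n$ have uniformly bounded row norms, $\xi\in\mathcal H$, and $\xi'\in\mathcal S_{|X|}$. Suppose that $\ell_n(\mathsf C(f_1,f_2))\to0$ for all admissible pairs. Then, for every bond and every $\tau>0$,*
$$\int_0^\tau\ell_n(K_{xy}(t))\,dt\to0 .$$

*Proof.* The operator $P_x$ commutes with the interaction. So $P_x(t)$ has the strong derivative $\dot P_x(t)$, where $\dot P_x=i[H,P_x]$ is a local family. Put
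$$k^n_{xy}(t_1,t_2)=\ell_n([P_x(t_1),P_y(t_2)]),\qquad b^n_{xy}(t)=\partial_2k^n_{xy}(t,t).$$
Then
$$k^n_{xy}(t,t)=0,\qquad b^n_{xy}(t)=ih(x-y)\,\ell_n(K_{xy}(t))\quad\text{for }x\ne y.\tag{12}$$
Apply Lemma 2(b) twice. For every $j$, the functions $k^n_{xy}$, $\partial_1k^n_{xy}$, $\partial_2k^n_{xy}$ and $\partial_1\partial_2k^n_{xy}$ are bounded by
$$C_j\frac{(1+|t_1-\theta_1\cdot x|)^{j'}(1+|t_2-\theta_2\cdot y|)^{j'}}{(1+|t_1|+|t_2|+|x|+|y|)^j},\tag{13}$$
uniformly in $n,\theta_1,\theta_2$. This justifies all interchanges of sums, integrals and limits below.

From any subsequence, extract a further one along which these functions and $b^n_{xy}$ converge weak-$*$ in $L^\infty_{\rm loc}$, for all $x,y$. Denote the limits by dropping $n$. It suffices to show that $b_{xy}=0$.

Consider
$$\mathcal I=\sum_{x,y}\iint_{t_1<t_2}u_1(t_1-\theta_1\cdot x)\,u_2(t_2-\theta_2\cdot y)\,k_{xy}(t_1,t_2)\,dt_1dt_2 .$$
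By (13), $\mathcal I$ is continuous in $\theta_1,\theta_2$ and in the Schwartz functions $u_1,u_2$. By hypothesis it vanishes when $\theta_1$ is near $e$, $\theta_2$ is near $-e$, and $u_1,u_2$ have the form (8). Since $C_c^\infty$ is dense in Schwartz space, it vanishes for all $u_i$ whose Fourier transforms are smooth and compactly supported away from the zeros of $\hat g$.

Fix $\chi_1,\chi_2$ with $\hat\chi_i\in C_c^\infty$. By (H3) we may take $u_1(t)=e^{-i\omega t}\chi_1(t)$ and $u_2(t)=e^{i\omega t}\chi_2(t)$, for every sufficiently large real $\omega$. Put
$$\chi_{xy}(t_1,t_2)=\chi_1(t_1-\theta_1\cdot x)\,\chi_2(t_2-\theta_2\cdot y).$$
At finite $n$, integrate by parts in $t_2$ and then in $t_1$. The first boundary term vanishes by (12). Letting $n\to\infty$ gives
$$0=-\omega^2\mathcal I=\sum_{x,y}e^{i\omega(\theta_1\cdot x-\theta_2\cdot y)}\left[\int\chi_{xy}(t,t)b_{xy}(t)\,dt-\iint_{t_1<t_2}e^{i\omega(t_2-t_1)}\partial_1\partial_2(\chi_{xy}k_{xy})\,dt_1dt_2\right].$$
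By the Riemann–Lebesgue lemma and (13), the sum of the double integrals tends to zero as $\omega\to\infty$. What remains is an absolutely convergent trigonometric series in $\omega$ that tends to zero. Averaging in $\omega$ shows that its coefficient at each frequency vanishes.

If $\nu\ge2$, the map $(x,y)\mapsto\theta_1\cdot x-\theta_2\cdot y$ is injective on $\mathbb Z^{2d}$ for almost every $(\theta_1,\theta_2)$. For such directions, $\int\chi_{xy}(t,t)b_{xy}(t)\,dt=0$ for all $\chi_1,\chi_2$. Since $b_{xy}$ is polynomially bounded, $b_{xy}=0$.

If $d=\nu=N=1$, the frequency is $\pm(x+y)$, and $b_{xy}=0$ for $|x-y|>1$. The even frequencies give $b_{xx}=0$. Also $b_{xy}=b_{yx}$, and $\sum_yb_{xy}=0$ because $\sum_yP_y$ is a scalar. Hence $b_{x,x+1}=-b_{x-1,x}$. Since $U(t)$ preserves $\mathcal S_{|X|}$, we have $b_{x,x+1}\to0$ locally uniformly as $|x|\to\infty$. So again all $b_{xy}$ vanish. ∎

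## 5. Compactness

**Proposition 7.** *Every quiet sequence has a norm-convergent subsequence.*

*Proof.* **Step 1: the separation $\tilde X-X$ is tight.**

Suppose not. Along a subsequence, $\|1(|\tilde X-X|\ge2r_n)\Psi_n\|_p\ge c>0$ with $r_n\to\infty$. For bounded Lipschitz $\chi$, the commutator of $L$ with $\chi((\tilde X-X)/r_n)$ has norm $O(1/r_n)$. Multiplication by such a cutoff therefore preserves quietness.

Covering the directions by finitely many cones, we obtain a quiet sequence that is supported as in Lemma 5(II) and has norms bounded below. Call it again $\Psi_n$. We show that $\Psi_n\to0$, which is a contradiction.

Fix a bond $\{0,y\}$ and a number $m$. Put
$$\eta_n=1(Z\le m)1(X=0)K_{0y}\Psi_n,\qquad\ell_n(O)=\langle O^*\eta_n,\Psi_n\rangle .$$
By Lemmas 5(II) and 6, $\int_0^\tau\ell_n(K_{0y}(t))\,dt\to0$ for every $\tau$. By (6) and the inequality $|\xi|_d^2\le\|\xi\|\,|\xi|_{2d}$, the functions $\ell_n(K_{0y}(t))$ are equicontinuous at $t=0$. Hence
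$$\|\eta_n\|^2=\ell_n(K_{0y})\to0 .$$
Letting $m\to\infty$ and using quietness gives $W^2\Psi_n\to0$ in $\mathcal H_p$. That is, $\Pi_0\Psi_n\to0$.

Suppose that $\Pi_j\Psi_n\to0$. Then $\Pi_j(t)\Psi_n\to0$ for each $t$, so (3) gives
$$\frac1t\int_0^t[S,\Pi_j](t')\Psi_n\,dt'\to0 .$$
Splitting $\Psi_n$ at $Z=\Lambda\geq1$ and using (6), we obtain
$$\limsup_n\|[S,\Pi_j]\Psi_n\|_p\le Ct\sqrt\Lambda+C/\sqrt\Lambda .$$
Let $t\to0$ and then $\Lambda\to\infty$. This gives $\Pi_jS\Psi_n\to0$. Since $\Pi_{j+1}\le C(\Pi_j+S\Pi_jS)$, it follows that $\Pi_{j+1}\Psi_n\to0$. By (3), $\Psi_n\to0$.

**Step 2: the bosons occupy finitely many modes.**

By Step 1, it suffices to show that for each $m$ the sequence $\xi_n=1(X=0,|\tilde X|\le m)\Psi_n$ is precompact in $\mathcal H$. On its support $w_++w_-\ge c_me^{\kappa|s|}$. By quietness, up to an error with arbitrarily small $\limsup$, the vector $\xi_n$ has a bounded number of bosons, all in a region $\{|s|\le s_0\}$.

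Choose an orthonormal basis of $L^2([-s_0,s_0]\times S^{\nu-1})$. Let $q_j$ project onto the closed span of all but its first $j$ elements. Let $\Delta_{j,t}$ project onto the states with at least one boson in $e^{-it\omega}\operatorname{Ran}q_j$. It remains to prove
$$\lim_{j\to\infty}\limsup_n\|\eta_{n,j}\|=0,\qquad\text{where }\eta_{n,j}=\Delta_{j,0}\,\xi_n.\tag{14}$$

Factorizing the Fock space gives
$$\|[\Phi(f),\Delta_{j,t}]\|\le2\|q_je^{it\omega}f\| .$$
The right side is at most $2\|f\|$, and tends to zero as $j\to\infty$. By (1), both particle positions are tight in $U(t)\eta_{n,j}$, uniformly in $n$, $j$ and $t\in[0,T]$. Duhamel's formula and dominated convergence then show, for fixed $T$, that
$$\sup_n\|(1-\Delta_{j,T})U(T)\eta_{n,j}\|\to0\qquad(j\to\infty).$$

Now write $\|\eta_{n,j}\|^2=\langle U(T)\eta_{n,j},U(T)\Psi_n\rangle$. Insert $I_T$, with $Y=\max(|X|,|\tilde X|)$, using Lemma 2(a), and then insert $\Delta_{j,T}$. On the range of $I_T\Delta_{j,T}$ there is a boson with $s\ge T-s_0$, so $Z\ge ce^{cT}$ there. By quietness,
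$$\limsup_j\limsup_n\|\eta_{n,j}\|^2\le C/T+CT^{d/2}e^{-cT/2}.$$
Letting $T\to\infty$ proves (14). ∎

## 6. Eigenvectors

**Proposition 8.** *For $p\ne0$, $L$ has no eigenvectors in $\mathcal H_p$. In $\mathcal H_0$, every eigenvector is a multiple of $\Omega$.*

*Proof.* Fix $E\in\mathbb R$ and $A\in\mathcal M_p$. Let $R\in\mathcal M_p$ be a weak cluster point of $T^{-1}\int_0^Te^{-iEt}A(t)\,dt$ as $T\to\infty$. By the mean ergodic theorem,
$$R(t)=e^{iEt}R,\qquad R\Omega=1_{\{E\}}(L)A\Omega .$$
By Lemma 1(c), it suffices to show that $R$ is a scalar. Note that $\mathcal M_p$ contains no nonzero scalar when $p\ne0$.

**Step 1: $R$ commutes with $K_{xy}$ for every bond.**

By Lemmas 4 and 5(I) and density, both $\Psi=\Omega$ and $\Psi=R\Omega$ satisfy
$$\langle(\mathsf C+\tilde{\mathsf C})^*\eta,\Psi\rangle=0\qquad\text{for all }\eta\in\mathcal S:=\mathcal S_{\max(|X|,|\tilde X|)}.$$
Let $\Omega^z$ be the column $\tilde x=z$ of $\Omega$. It lies in $\mathcal S$ by Lemma 1(a).

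The operator $\mathsf C$ preserves columns. So for $\eta'\in\mathcal S$ supported in column $z$,
$$\langle\tilde{\mathsf C}^*\eta',\Omega\rangle=-\langle\eta',\mathsf C\Omega^z\rangle .$$
Since $\tilde{\mathsf C}^*$ is continuous on $\mathcal S_{|\tilde X|}$, this identity extends to all $\eta'\in\mathcal H$ supported in column $z$.

The operator $R^*$ preserves columns and commutes with $\tilde{\mathsf C}^*$ on $\mathcal S_{|\tilde X|}$. For $\eta\in\mathcal S$ in column $z$, we therefore get
$$\langle\mathsf C^*\eta,R\Omega^z\rangle=-\langle\tilde{\mathsf C}^*\eta,R\Omega\rangle=-\langle\tilde{\mathsf C}^*R^*\eta,\Omega\rangle=\langle R^*\eta,\mathsf C\Omega^z\rangle .$$
Thus Lemma 6 applies to the constant sequence
$$\ell(O)=\langle O^*\eta,R\Omega^z\rangle-\langle R^*\eta,O\Omega^z\rangle .$$
By continuity in $t$, it gives $\ell(K_{xy})=0$. As $\eta$ and $z$ are arbitrary, $[K_{xy},R]\Omega=0$. By Lemma 1(c), $[K_{xy},R]=0$.

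**Step 2: $R$ commutes with $\mathcal B(\ell^2)\otimes1$.**

Let $\mathfrak A$ be the von Neumann algebra of elements of $\mathcal M$ that commute with $R$ and $R^*$. It is invariant under the time evolution.

For each bond, $\mathfrak A$ contains the sign of $K_{xy}$, which is $(|x\rangle\langle y|+|y\rangle\langle x|)\otimes\Pi_0$. Multiplying the squares of these operators for two bonds $\{x,x\pm z\}$ gives $|x\rangle\langle x|\otimes\Pi_0$. Since the bonds connect the lattice, $\mathcal B(\ell^2)\otimes\Pi_0\subset\mathfrak A$.

Suppose that $\mathcal B(\ell^2)\otimes\Pi_j\subset\mathfrak A$. By (3), $\mathfrak A$ contains $[S,\Pi_j]\Pi_j=(1-\Pi_j)S\Pi_j$. Hence it contains the partial isometry $J$ in the polar decomposition of this matrix. Since $J\Pi_jJ^*=\Pi_{j+1}-\Pi_j$, we obtain $\mathcal B(\ell^2)\otimes\Pi_{j+1}\subset\mathfrak A$. By (3), this proves Step 2.

**Step 3: $R$ is a scalar.**

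By Step 2, $R$ is an $N\times N$ matrix of field observables $R_{ij}$. Since $R\in\mathcal M_p$, each nonzero $R_{ij}\mathrm{vac}$ is an eigenvector of the field translations. These have no eigenvectors orthogonal to the vacuum. The vacuum is separating, so $R$ is a numerical matrix.

Differentiating $R(t)=e^{iEt}R$ gives the form identity
$$[S,R]+\lambda\sum_x|x\rangle\langle x|\otimes[W,R]\,\Phi(g_x)=ER .$$
Hence $[W,R]=0$ and $[S,R]=ER$. Then $R^*R$ commutes with $S$ and $W$, so it is a scalar by (H2). If $R\ne0$, then $R$ is invertible and $R^{-1}SR=S+E$. Taking traces gives $E=0$, and (H2) shows that $R$ is a scalar. ∎

## 7. Spectral gap and proof of Theorem 1

From now on $\delta_+=\delta_-=\delta$. Note that $\Xi^{\pm1}\le(1+Z)^{1/2}$ and $\Omega\in D(Z^{1/2})$.

**Proposition 9.** *For each $p$ there are $\delta,\gamma,C>0$ such that, on $\mathcal H_p$,*
$$\|e^{t\mathcal A}-\mathsf P\|\le Ce^{-\gamma t}\qquad(t\ge0).$$
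*Here $\mathsf P=0$ if $p\ne0$, and $\mathsf P=|\Xi\Omega\rangle\langle\Xi^{-1}\Omega|/\|\Omega\|_0^2$ if $p=0$.*

*Proof.* By Lemma 3, $e^{t\mathcal A}\mathsf P=\mathsf Pe^{t\mathcal A}=\mathsf P$. So $\ker\mathsf P$ is invariant. We claim that for some $\delta>0$,
$$\|(\mathcal A-z)\xi\|\ge\delta\|\xi\|\qquad\text{for all }\xi\in D(L)\cap\ker\mathsf P,\ \ \operatorname{Re}z\ge0.\tag{15}$$

Otherwise there are $\delta_n\to0$, numbers $z_n$ with $\operatorname{Re}z_n\ge0$, and unit vectors $\xi_n\in\ker\mathsf P_n$ with $\|(\mathcal A_n-z_n)\xi_n\|\le\delta_n$. Taking the real part of the scalar product with $\xi_n$ and using (5) gives
$$\operatorname{Re}z_n+c\|\Theta_n^{1/2}\xi_n\|^2\le C\delta_n .$$
By (5) again, $B_n\xi_n\to0$, and hence $(L+\operatorname{Im}z_n)\xi_n\to0$. Since $\Theta_n\ge\delta_nZ/(1+\delta_nZ)$, we also have
$$\|1(Z>\Lambda)\xi_n\|^2\le C(1+\delta_n\Lambda)/\Lambda .$$
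So $\xi_n$ is quiet.

By Proposition 7, a subsequence converges to a unit vector $\xi$. It satisfies $|\langle\xi,U(t)\xi\rangle|=1$ for all $t$, so it is an eigenvector. By Proposition 8, $p=0$ and $\xi$ is a multiple of $\Omega$. But $\langle\Xi_n^{-1}\Omega,\xi_n\rangle=0$, and $\Xi_n^{-1}\Omega\to\Omega$ by dominated convergence. This contradiction proves (15).

The resolvent of $\mathcal A$ on $\ker\mathsf P$ exists for large $\operatorname{Re}z$. By (15) and connectedness, it exists on the whole half-plane $\operatorname{Re}z\ge0$ and is bounded there by $1/\delta$.

The Gearhart–Prüss theorem [EN, Theorem V.1.11] states that a strongly continuous semigroup on a Hilbert space decays exponentially in norm if its resolvent exists and is uniformly bounded on $\operatorname{Re}z>0$. This completes the proof. ∎

**Proof of Theorem 1.** Let $\hat\mu_t(p)=\sum_xe^{-ip\cdot x}\mu_t(x)$. Put
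$$L(p)=e^{-ip\cdot X}Le^{ip\cdot X}=L+\varepsilon(k+p)-\varepsilon(k),\qquad\Upsilon_p=\sum_lT_l\,e^{-ip\cdot X}\Upsilon\in\mathcal H_0 .$$
Since $\Upsilon\in D(\mathcal E^2)$, the vector $(1+Z)^{1/2}\Upsilon_p$ is analytic in $p$ in a complex neighbourhood of $\mathbb T^d$. By Lemmas 1(b) and 3, for real $p$,
$$\hat\mu_t(p)=\langle\Omega,e^{-itL(p)}\Upsilon_p\rangle_0=\langle\Xi^{-1}\Omega,e^{t\mathcal A(p)}\Xi\Upsilon_p\rangle_0 .\tag{16}$$
Here
$$\mathcal A(p)=\mathcal A-i\,\Xi\big(\varepsilon(k+p)-\varepsilon(k)\big)\Xi^{-1}$$
acts on $\mathcal H_0$. The difference $\mathcal A(p)-\mathcal A$ is bounded and analytic in $p$. For real $p$, $\mathcal A(p)$ is unitarily equivalent to $\mathcal A$ on $\mathcal H_p$.

*Momenta away from zero.* Exponential decay of a semigroup is stable under small bounded perturbations of its generator. Proposition 9 and compactness therefore give
$$|\hat\mu_t(p)|\le Ce^{-\gamma t},\tag{17}$$
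with $C,\gamma>0$ uniform on each compact subset of $\mathbb T^d\setminus\{0\}$.

*Momenta near zero.* The operator $e^{\mathcal A(0)}$ has the simple eigenvalue $1$, and the rest of its spectrum lies in a disc of radius less than $1$. Apply analytic perturbation theory to $e^{\mathcal A(p)}$. For complex $p$ near $0$, the right side of (16) equals
$$c(p)e^{tz(p)}+O(e^{-\gamma t}),\tag{18}$$
where $c$ and $z$ are analytic, $c(0)=1$ and $z(0)=0$.

The same expansion, with the same $z$, holds for
$$m_t(p)=\langle\Omega,e^{-itL(p)}\Omega\rangle_0/\|\Omega\|_0^2 .$$
The reflection $(x,\tilde x,\theta)\mapsto(-x,-\tilde x,-\theta)$ preserves $L$ and $\Omega$. So $m_t$ is even, $\nabla z(0)=0$, and $\langle V\rangle_\beta=0$. Define the symmetric matrix $D$ by
$$z(p)=-p\cdot Dp+O(|p|^3).$$

*Proof of (a).* Differentiate (18) twice at $p=0$, using Cauchy's estimate for the error. This gives (a), and shows that $D$ is real and nonnegative.

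*Positivity of $D$.* Suppose that $e\cdot De=0$ for a unit vector $e$. By (a), $\sum_x(e\cdot x)^2\mu_t(x)$ is bounded in $t$. If $p$ is a small nonzero multiple of $e$, then $\operatorname{Re}\hat\mu_t(p)\ge\frac12$ for all $t$. This contradicts (17).

*Proof of (b).* Since $D>0$, (18) gives, for small real $p$,
$$|\hat\mu_t(p)-e^{-tp\cdot Dp}|\le C(|p|+t|p|^3)e^{-ct|p|^2}+Ce^{-\gamma t}.$$
Fourier inversion and (17) give the uniform estimate. For each $r$, this estimate implies $\ell^1$ convergence on $\{|x|\le r\sqrt t\}$. By (a), the tails are uniformly small for large $r$. Arbitrary $\rho$ are treated by approximation in trace norm.

*Proof of (c).* For $\psi,\psi'\in D(Z^{1/2})\subset\mathcal H_0$, Lemma 3 and Proposition 9 give
$$\langle\psi',U(t)\psi\rangle_0=\frac{\langle\psi',\Omega\rangle_0\langle\Omega,\psi\rangle_0}{\|\Omega\|_0^2}+O(e^{-\gamma t}).\tag{19}$$
By density, the convergence holds for all $\psi,\psi'$, without a rate. Now $\langle A\rangle_{\rho,t}=\langle U(t)\Upsilon_0,A\Omega\rangle_0$ for $A\in\mathcal M_0$, and $\langle\Upsilon_0,\Omega\rangle_0=1$. If $A$ is a particle observable of finite range, then $A\Omega\in D(Z^{1/2})$. This proves (c).

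*Proof of (d).* We have $V_j\Omega\in D(Z^{1/2})$ and $\langle V\rangle_\beta=0$. So $\mathcal C(t)$ decays exponentially by (19). By Duhamel's formula, the quadratic term in $p$ of $\operatorname{Re}m_t(p)$ is
$$-\operatorname{Re}\int_0^t(t-t')\,p\cdot\mathcal C(t')p\,dt' .$$
By (18) for $m_t$, this term is $-t\,p\cdot Dp+O(1)$. Divide by $t$ and let $t\to\infty$. ∎

## 8. Proof of Theorem 2

On a single site, $X=\tilde X=0$ and $\mathcal H_0=\mathcal H$. Lemmas 1–5 and Proposition 7 hold with the same proofs, and Step 1 of Proposition 7 is vacuous. In Proposition 8, only the proof that $R$ is a numerical matrix must be replaced.

Let $\Psi$ be an eigenvector, $f$ a test function, and $\eta$ a finite-boson vector. The proof of (11) gives
$$\langle a^*(f)\eta,\Psi\rangle=\int_{-\infty}^0\langle\eta,(j_f+\tilde j_f)(t)\Psi\rangle\,dt=-\int_0^\infty\langle\eta,(j_f+\tilde j_f)(t)\Psi\rangle\,dt .\tag{20}$$
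Apply the second equality to $\Omega$ and to $R\Omega$. Since $\tilde j_f$ commutes with $R$, Lemma 1(c) shows that $R$ commutes with $\int u(t)W(t)\,dt$ for all $u$ of the form (8). These $u$ are dense in Schwartz space, because $\hat g$ has no real zeros. So $R$ commutes with every $W(t)$.

The first equality in (20) now gives
$$\langle a^*(f)\eta,R\Omega\rangle=\langle\eta,R\,a(f)\Omega\rangle .$$
Let $\mathsf M$ be a product of operators $\tilde Q(\sigma)$. Both $\mathsf M$ and $[a(f),\mathsf M]$ are polynomials in right operators, so they commute with $R$. Applying the last identity to $\mathsf M^*\eta$ in place of $\eta$, we find that it also holds with $\mathsf M\Omega$ in place of $\Omega$.

Summing the series for $\Gamma^{-1}$ gives
$$\langle a^*(f)\eta,R\Omega_0\rangle=\langle\eta,R\,a(f)\Omega_0\rangle=0 .$$
Thus $R\Omega_0$ lies in the vacuum sector, and $R$ is a numerical matrix.

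Hence Propositions 8 and 9 hold, and so does (19). By (19), a dense set of vectors in $\Omega^\perp$ has absolutely continuous spectral measures. The proof of Theorem 1(c) gives exponential convergence of the reduced density matrix.

Finally, $\Omega$ is separating, so the vectors $A'\Omega$ with $A'\in\mathcal M'$ are dense. For these vectors and $A\in\mathcal M$,
$$\langle A'\Omega,A(t)A'\Omega\rangle=\langle U(t)A'^*A'\Omega,A\Omega\rangle\to\|A'\Omega\|^2\langle A\rangle_\beta .$$
This extends to all normal states by approximation. ∎
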